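\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[shortlabels]{enumitem}
\setlist{leftmargin=*}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\epsilon}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\Fr}{\mathrm{Fr}}
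\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Mordell--Lang for abelian $t$-modules]{A note on the
Ax--Lindemann--Weierstrass theorem and the Mordell--Lang conjecture for
abelian $t$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Mordell--Lang conjecture of Denis, in corrected form, for all
abelian $t$-modules of generic characteristic. This includes the
Manin--Mumford conjecture for such modules. The proof rests on an
Ax--Lindemann--Weierstrass theorem, which we obtain from the stabilizer
argument of Peterzil and Starchenko and then reduce modulo a prime. It needs
neither point counting nor uniformizability.
\end{abstract}

\maketitle

\section{Introduction}

The abelian $t$-modules of Anderson \cite{And} are the function field
analogues of abelian varieties. Those of dimension one are the Drinfeld
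modules, and the tensor powers of the Carlitz module are the basic examples in
higher dimension. In \cite{Den}, Denis conjectured that a subvariety of a
$t$-module meets a submodule of finite rank in finitely many cosets of
algebraic submodules.

The published cases concern products of Drinfeld modules. Scanlon \cite{Sc1}
proved the torsion case for powers of one Drinfeld module. Ghioca
\cite{Gh1,Gh2} treated modules of finite rank under genericity assumptions,
and Ghioca and Tucker \cite{GT} treated finitely generated modules of rank one.
Recently Binyamini, Novikov and Saettone \cite{BNS} applied the Pila--Zannier
method to the torsion of a product of two Drinfeld modules of equal rank,
proving the required Ax--Lindemann--Weierstrass theorem (ALW) by counting
points. For general $t$-modules, Demangos \cite{Dem} showed that the statement
of Denis must be modified, and proposed corrected conjectures for abelian
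uniformizable $t$-modules. As far as we know, even the torsion case has
remained open.

Peterzil and Starchenko \cite{PS} noticed that over $\mathbb C$ one can prove
ALW for commutative groups without counting. They consider the set $\Sigma$ of
translations that move a piece of an algebraic set into the preimage of a given
subvariety. This set is definable, it is mapped into the stabilizer of the
subvariety, and a finiteness property of definable sets completes the proof.
Here we carry their idea to characteristic $p$. The set $\Sigma$ turns out to
be Zariski closed, and the Noetherian property takes the place of
o-minimality. There is a further benefit. Being defined by finitely many
equations, $\Sigma$ can be reduced modulo a prime, and this is what leads to
the Mordell--Lang statement.

\subsection{Statement of the results}

Let $\Omega$ be an algebraically closed field of characteristic $p$ containing
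$\FF_q$, and let $\theta\in\Omega$ be transcendental over $\FF_q$. A
\emph{$t$-module} is a group $E=\GG_a^g$ with an action $a\mapsto\phi_a$ of
$\FF_q[t]$ by $\FF_q$-linear endomorphisms, such that $d\phi_t-\theta$ is
nilpotent. It is \emph{abelian} if the additive polynomials on $E$ form a
finitely generated $\Omega[t]$-module, where $t$ acts by composition with
$\phi_t$. A submodule $\Gamma\subseteq E(\Omega)$ has \emph{finite rank} if
$\Gamma\otimes\FF_q(t)$ is finite dimensional.

\begin{thm}[Mordell--Lang]\label{thm:main}
Let $E$ be an abelian $t$-module, $\Gamma\subseteq E(\Omega)$ a submodule of
finite rank and $X\subseteq E$ a closed subvariety. Then there are
$\gamma_1,\dots,\gamma_k\in\Gamma$ and connected algebraic subgroups
$B_1,\dots,B_k$ of $E$ such that $\gamma_i+B_i\subseteq X$, the torsion points
of $B_i$ are Zariski dense in $B_i$, and
\[ X\cap\Gamma=\bigcup_{i=1}^k(\gamma_i+B_i)\cap\Gamma. \]
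\end{thm}

Taking $\Gamma=E_\tors$ gives the Manin--Mumford statement. The class of
subgroups is optimal: if $\Gamma\supseteq E_\tors$, then $\Gamma$ is dense in
every coset of this form.

\begin{thm}\label{thm:pure}
In Theorem \ref{thm:main}, suppose that $E$ is pure in the sense of
\cite{And}, or is a power of a simple $t$-module. Let $n$ be the least power of
$p$ for which $d\phi_{t^n}$ is scalar. Then the $B_i$ can be taken to be
$\FF_q[t^n]$-submodules. In particular they can be taken to be submodules when
$d\phi_t=\theta$.
\end{thm}

\begin{rem}
The restrictions in these statements are necessary. For examples of this kind
see \cite{Dem}, and also \cite{BNS}. Let $\tau(x)=x^p$.

If $q=2$, the tensor square of the Carlitz module is given by
$\phi_t(x,y)=(\theta x+y,\,x^2+\theta y)$. The line $x=0$ has dense torsion and
is stable under $\phi_{t^2}$, but not under $\phi_t$.

If $q=p$, consider the product of the Drinfeld modules $\theta+\tau$ and
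$(\theta^{1/p}+\tau)^p$, which is not pure. The curve $x=y^p$ has dense torsion
and is stable under no nonconstant element of $\FF_p[t]$.

Finally, the non-abelian module $\phi_t=\theta$ on $\GG_a^2$, with
$\Gamma=\FF_q[\theta]^2$ and the curve $y=x^{p+1}$, violates Theorem
\ref{thm:main}.
\end{rem}

Besides \cite{PS}, we borrow several ideas. The use of jets goes back to Manin
and Buium \cite{Bui}, and reduction modulo a power of a prime to Raynaud
\cite{Ray}. The separation of Frobenius slopes in Section \ref{sec:local} is in
the spirit of Chai \cite{Chai}. The passage from a degree bound to a height
inequality follows Habegger \cite{Hab}. Section \ref{sec:rank} adapts the
methods of Hrushovski \cite{Hru}, Pink and Roessler \cite{PR} and Scanlon
\cite{Sc1,Sc2}, and the reduction to finitely generated modules used in
\cite{Gh2}.

\section{Preliminaries}

Let $n$ be as in Theorem \ref{thm:pure}. Restricting the action to $\FF_p[t^n]$
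preserves the torsion, finite rank and the property of being abelian. So from
now on
\[ A=\FF_p[t],\qquad d\phi_t=\theta,\qquad E \text{ is abelian}. \]
We also assume that $\Omega$ has infinite transcendence degree. Subvarieties
and algebraic subgroups are closed and reduced. An \emph{algebraic submodule}
is a connected algebraic subgroup stable under $\phi_t$.

\subsection{Vector groups}

For $G\cong\GG_a^k$ let $M(G)$ be the module of additive polynomials on $G$. It
is finitely generated over the Noetherian ring $\Omega\{\tau\}$. We use the
following standard facts \cite[IV, \S3]{DG}. Every algebraic subgroup $B$ of $G$
is the zero set of additive polynomials. If $B$ is connected, then $B$ and
$G/B$ are powers of $\GG_a$, and $M(G)\to M(B)$ is onto.

Call an endomorphism $\Psi$ of $G$ \emph{abelian} if $d\Psi$ is invertible and
$M(G)$ is finitely generated over $\Omega[t]$, with $t$ acting through $\Psi$.
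Then $M(G)$ is free over $\Omega[t]$, of some rank $\rk G$, and $\Psi$ is an
\'etale isogeny whose kernel has $p^{\rk G}$ elements \cite[\S1]{And}. Being
abelian passes to stable connected subgroups and to the quotients by them.
Equivariant isogenies preserve the rank. Our examples are $\phi_a$ for
nonconstant $a$, and
\[ \Psi_{\mathbf n}=(\phi_{t^{n_1}},\dots,\phi_{t^{n_k}})\quad\text{on }E^k,
\qquad n_i\geq1. \]
We write $g=\dim E$ and $r=\rk E$.

\begin{lem}\label{lem:dense}
Torsion is dense in every connected $\Psi_{\mathbf n}$-stable subgroup $B$ of
$E^k$.
\end{lem}
\begin{proof}
Let $B''$ be the closure of $\bigcup_j B\cap\ker\Psi_{\mathbf n}^j$ and $B'$ its
identity component. Then $p^{j\rk B}\leq[B'':B']\,p^{j\rk B'}$ for all $j$, so
$\rk B'=\rk B$. Hence the surjection $M(B)\to M(B')$ is injective, and $B'=B$.
\end{proof}

\subsection{The exponential}

Let $\TT_E$ be the Lie algebra of $E$. There is a unique series
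$\exp=\sum_{j\geq0}e_j\tau^j$ with matrix coefficients such that $e_0=1$ and
$\exp(\theta z)=\phi_t(\exp z)$. It satisfies $\exp(a(\theta)z)=\phi_a(\exp z)$
for all $a$. We regard it as an isomorphism of formal groups. Fix an absolute
value $|\cdot|_\infty$ on the algebraic closure of $\FF_p(\theta)$ with
$|\theta|_\infty=p$.

\begin{lem}\label{lem:cone}
Let $\Psi$ be an endomorphism of $G=E^k$ with $\Psi\circ\exp=\exp\circ\Lambda$,
where $\Lambda$ is linear. Suppose that $\TT_G=\bigoplus V_i$, where $V_i$ is
$\Lambda$-stable and the eigenvalues of $\Lambda$ on $V_i$ are algebraic over
$\FF_p(\theta)$, of absolute value $\kappa^{n_i}$. Here $\kappa>1$ and the $n_i$
are positive integers. Give the coordinates on $V_i$ weight $n_i$.

Let $W\ni0$ be an irreducible subvariety with $\Psi(W)\subseteq W$, and let $I$
be the ideal of power series generated by the $f\circ\exp$, $f\in I(W)$. Then
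$I$ contains the homogeneous components of its elements. These components
define a weighted cone $\mathcal C$ of dimension $\dim W$, and
$\exp(\sum c_i\zeta^{n_i})\in W(\Omega[[\zeta]])$ whenever
$\sum c_i\in\mathcal C$, $c_i\in V_i$.
\end{lem}
\begin{proof}
The ideal $I$ is stable under $F\mapsto F\circ\Lambda$. On polynomials of weight
$s$ the eigenvalues of this operator have absolute value $\kappa^s$. So, modulo
terms of arbitrarily large weight, the projection to weight $s$ is a polynomial
in the operator. Since ideals of a power series ring are closed, the first
assertion follows. Thus $\exp$ identifies the formal germs of $\mathcal C$ and
$W$ at $0$, which gives the rest.
\end{proof}

In particular, an irreducible $W\ni0$ in $E$ that is stable under some
$\phi_{t^n}$ is stable under every endomorphism that $\exp$ conjugates to a
scalar.

\subsection{Heights}

Let $K\subset\Omega$ be a finitely generated field over which $E$ is defined.
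We take $K$ so large that some $\Omega[t]$-basis $m_1,\dots,m_r$ of $M(E)$ is
defined over $K$, and the coordinates and the $m_i^p$ are $K[t]$-combinations of
the $m_i$. Torsion points lie in $E(K^{\sep})$.

Write $\theta=u_1^e$, where $e$ is a power of $p$ and $u_1\in K\setminus K^p$.
Complete $u_1$ to a separating transcendence basis $u_1,\dots,u_l$ of $K$, and
put
\[ K_0=\FF_p(u_1,\dots,u_l),\qquad D=\max(e,[K:K_0]). \]
Let $h$ be the Weil height on affine spaces over $\bar K$ given by the prime
divisors of $\PP^l_{\FF_p}$. There are finitely many points of bounded height
and bounded degree over $K$, and the usual height machine applies
\cite[Chapters 3, 4]{Lang}.

\begin{lem}\label{lem:expand}
Let $a\in A$ be nonconstant. There are $C\geq1$, $\lambda>1$ and a finite set
$\mathcal S\subset K$ such that, for every non-archimedean absolute value on an
extension $K'$ of $K$, every $x\in E(K')$ and every $k\geq0$,
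\[ \log^+|x|\leq C\lambda^{-k}\log^+|\phi_a^k(x)|+Cc,\qquad
\text{where }c=\max_{b\in\mathcal S}\log^+|b|. \]
Consequently $h(x)\leq C\lambda^{-k}h(\phi_a^k(x))+O(1)$ on $E(\bar K)$.
\end{lem}
\begin{proof}
Let $\mathbf m$ be a tuple of generators of $K\{\tau\}^g$ over $K[a]$ that
includes the coordinates. Put $U_k=\log^+|\mathbf m(\phi_a^k(x))|$. Expressing
$\mathbf m^p$ through the generators, we find $s$, $b$ and $\mathcal S$ with
\[ pU_k\leq\max_{0\leq j\leq s}U_{k+j}+c,\qquad U_{k+1}\leq bU_k+c,\qquad
U_k\leq b\log^+|\phi_a^k(x)|+c. \]
We may assume $U_0>c$. The first inequality shows that whenever $U_k>c$, there
is $1\leq j\leq s$ with $U_{k+j}-c\geq p(U_k-c)$. So for each $k$ there is
$k'\in[k,k+s]$ with $U_{k'}\geq p^{k/s}(U_0-c)$. The other two inequalities
bound $U_{k'}$ by a constant multiple of $\log^+|\phi_a^k(x)|+c$.
\end{proof}

\subsection{Local models}\label{ss:local}

Let $R$ be the integral closure in $K$ of $\FF_p[u_1,\dots,u_l,1/\Delta]$. For a
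sufficiently divisible polynomial $\Delta$, the ring $R$ is \'etale over this
subring and contains any prescribed finite subset of $K$. We always assume that
it contains the coefficients of $\phi_t$, of the $m_i$ and of the combinations
above. Then $R\{\tau\}^g$ is free over $R[t]$ with basis $m_1,\dots,m_r$.

It follows that every $\phi_a$, $a\neq0$, is finite over $R$. Indeed, the
functions $t^jm_i$ with $j<\deg a$ generate $R[E]$ over $\phi_a^*R[E]$, and
their $p$-th powers are linear combinations of them modulo
$\phi_a^*R\{\tau\}^g$. Over a regular base, $\phi_a$ is then also flat.

For each large $n$ there is $\bar u\in\FF_{p^n}^l$ such that
$\Delta(\bar u)\neq0$ and $\bar u_1$ generates $\FF_{p^n}$. Let $\fs$ be a
maximal ideal of $R$ above $\bar u$, with residue field $\FF_Q$. Let $\fp\in A$
be the minimal polynomial of the residue $\bar\theta$ of $\theta$. Then
$\deg\fp=n$ and $e'=[\FF_Q:A/\fp]\leq D$.

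Put $\CO=\FF_Q[[\eps]]$, with the valuation $v(\eps)=1$. Given
$\eps_2,\dots,\eps_l\in\eps\CO$, Hensel's lemma lifts $R\to\FF_Q$ to a
homomorphism $R\to\CO$ with $u_1\mapsto\bar u_1+\eps$ and
$u_i\mapsto\bar u_i+\eps_i$ for $i\geq2$. We call the resulting $t$-module over
$\CO$ a \emph{local model}. The homomorphism is injective on $\FF_p[\theta]$,
and $\varpi=\fp(\theta)$ has valuation $e$. Let $\Fr$ be the $Q$-power Frobenius
of the reduction $\bar E$.

\begin{lem}\label{lem:model}
A local model has the following properties.
\begin{enumerate}[(a)]
\item There is a monic $P\in A[T]$ of degree $r$ with $P(\Fr)=0$ on $\bar E$
and $P(0)\in\FF_p^*\fp^{e'g}$. Identifying $t$ with $\theta$, all its roots
$\omega$ satisfy $|\omega|_\infty>1$.
\item Let $x$ be a point over a complete valued extension of $\CO$. If
$v(x)>0$, then $v(\phi_\fp(x))\geq\min(v(x)+1,2v(x))$. The series $\exp$ is an
isometry of the polydisc $\{v>e\}$ onto itself. For $f\in\CO[x]$, the terms of
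degree $s$ in $f\circ\exp$ have coefficients of valuation at least $-es$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $\Theta$ be the matrix of $\tau$ on the free $\FF_Q[t]$-module
$\bar M=\FF_Q\{\tau\}^g$. The quotient $\bar M/\tau\bar M$ has dimension $g$ and
is killed by $t-\bar\theta$. So $\det\Theta$ is a unit times $(t-\bar\theta)^g$.

The matrix of $\Fr$ on $\bar M$ is the product of the Frobenius conjugates of
$\Theta$. Let $P$ be its characteristic polynomial. Conjugating the
coefficients permutes the factors cyclically, so $P\in A[T]$. The value of
$P(0)$ follows, and $P(\Fr)=0$ by Cayley--Hamilton. Since $\bar M$ is finite
over $\FF_Q[\Fr]$, the element $t$ is integral over $\FF_Q[\omega]$ for each
root $\omega$. Hence $|\omega|_\infty>1$.

(b) Write $\phi_\fp=\varpi+\sum_{i\geq1}b_i\tau^i$ with integral $b_i$. This
gives the first assertion. From
$(\varpi^{p^j}-\varpi)e_j=\sum_{i\geq1} b_ie_{j-i}^{(p^i)}$ we get
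$v(e_j)\geq-e(p^j-1)$ by induction. Thus $\exp(\varpi z)/\varpi$ has integral
coefficients and linear term $z$, which gives the other assertions.
\end{proof}

\section{Key observations}\label{sec:key}

Fix $c_1,\dots,c_k\in\TT_E$ and positive integers $n_1,\dots,n_k$. Put $G=E^k$,
$\Psi=\Psi_{\mathbf n}$, and
\[ \tilde\ell(\zeta)=(c_1\zeta^{n_1},\dots,c_k\zeta^{n_k}),\qquad
\alpha(\zeta)=\exp\tilde\ell(\zeta)\in G(\Omega[[\zeta]]). \]
Then $\Psi(\alpha(\zeta))=\alpha(\theta\zeta)$. The \emph{Zariski closure} of an
$\Omega[[\zeta]]$-point is the smallest subvariety containing it. Let
$W\subseteq\Af^1\times G$ be the Zariski closure of $(\zeta,\alpha(\zeta))$. It
is irreducible, contains $(0,0)$ and is stable under $(\theta,\Psi)$.

Our version of the set of translations of \cite{PS} is
\[ \Sigma=\bigl\{(u,x)\in\Af^1\times G\colon
\bigl(u+\zeta,\ x+\exp(\tilde\ell(u+\zeta)-\tilde\ell(u))\bigr)\in W\bigr\}. \]

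\begin{obs}\label{obs}
The set $\Sigma$ is Zariski closed and contains $W$.
\end{obs}
\begin{proof}
Evaluating $f\in I(W)$ at the point in the definition gives a series
$\sum_sf_s(u,x)\zeta^s$ whose coefficients are polynomials. These polynomials
define $\Sigma$. Substituting $x=\alpha(u)$ turns the series into
$f(u+\zeta,\alpha(u+\zeta))=0$. So $f_s\in I(W)$ for all $s$.
\end{proof}

\begin{claim}\label{claim:stab}
The fibre $H=\{x\colon(0,x)\in W\}$ equals $\{x\colon W+(0,x)=W\}$. In
particular it is a $\Psi$-stable algebraic subgroup.
\end{claim}
\begin{proof}
If $x\in H$, then $(0,x)\in\Sigma$, so $(\zeta,\alpha(\zeta))\in W-(0,x)$.
Taking Zariski closures gives $W\subseteq W-(0,x)$, hence equality. The other
inclusion holds because $(0,0)\in W$.
\end{proof}

\begin{claim}\label{claim:liou}
The group $H$ is the Zariski closure of $\alpha(\zeta)$.
\end{claim}
\begin{proof}
Clearly $H$ lies in this closure, so we must show that $\alpha(\zeta)\in H$. Let
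\[ M'=\{f(\alpha(\zeta))\colon f\in M(G),\ f|_H=0\}\subseteq
\zeta\Omega[[\zeta]]. \]
It suffices to prove $M'=0$. The space $M'$ is finitely generated over
$\Omega\{\tau\}$. It is also finitely generated over $\Omega[t]$, where $t$ acts
by $\zeta\mapsto\theta\zeta$.

The finitely generated algebra $\Omega[\zeta,M']$ consists of $H$-invariant
functions on $W$, and $\dim H\geq\dim W-1$. So it is the coordinate ring of a
curve. The substitution $\zeta\mapsto\theta\zeta$ preserves this ring and is an
automorphism of $\Omega(\zeta)$. Hence it is an automorphism of the function
field of the curve.

Thus for $y\in M'$ the functions $t^jy$ all have the same degree, and their
poles lie among the finitely many places at infinity. They therefore span a
finite dimensional space, and so $M'$ is finite dimensional. But $M'$ is closed
under $p$-th powers and lies in $\zeta\Omega[[\zeta]]$. Hence $M'=0$.
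\end{proof}

By a \emph{curve in $\TT_E$} we mean a polynomial map $\ell\colon\Af^1\to\TT_E$
with $\ell(0)=0$. Let $B_\ell$ be the Zariski closure of $\exp\ell(\zeta)$. If
$\ell=\sum c_i\zeta^{n_i}$, then $B_\ell$ is the image of $H$ under the sum map
$E^k\to E$. With Lemma \ref{lem:dense} we obtain the following.

\begin{prop}[ALW]\label{prop:alw}
For every curve $\ell$ in $\TT_E$, the variety $B_\ell$ is a connected algebraic
subgroup with dense torsion. In particular it is defined over $\bar K$.
\end{prop}

The group $B_\ell$ need not be a submodule, so $E/B_\ell$ need not be a
$t$-module. The next lemma provides a substitute for this quotient. Call $E$
\emph{balanced} if it has no simple subquotients $S,S'$ with $\dim S=\dim S'$
and $\rk S'=p^i\rk S$ for some $i\geq1$.

\begin{lem}\label{lem:quot}
If $\ell\neq0$, then $B_\ell$ contains a connected subgroup $H\neq0$ with dense
torsion that has the following properties.
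\begin{enumerate}[(a)]
\item $H\supseteq B_{\ell'}$ for a curve $\ell'\neq0$ of degree at most $r$.
\item There are an abelian $t$-module $E'$, with $\theta$ replaced by a
$p$-power of $\theta$, and a homomorphism of algebraic groups
$\pi\colon E\to E'$, such that $H$ has finite index in $\ker\pi$ and
$\pi^{-1}(E'_\tors)=H+E_\tors$. The map $\pi$ sends each submodule of finite
rank into a submodule of finite rank.
\item If $E$ is balanced, then $H$ is an algebraic submodule.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\ell(\zeta)=\sum_{p\nmid\nu}\ell_\nu(\zeta^\nu)$ with $\ell_\nu$
additive. For an additive polynomial $f$, the series
$f(\exp\ell_\nu(\zeta^\nu))$ involve disjoint sets of exponents. Hence
$B_{\ell_\nu}\subseteq B_\ell$, and we may assume
$\ell=\sum_{i=0}^kc_i\zeta^{p^i}$.

Then $B_\ell$ is the image, under the sum map $\beta\colon E^{k+1}\to E$, of a
nonzero connected subgroup stable under $\Psi=(\phi_{t^{p^i}})_{0\leq i\leq k}$.
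Inside that subgroup choose a minimal nonzero connected $\Psi$-stable subgroup
$B$. Put $H=\beta(B)$. Its torsion is dense by Lemma \ref{lem:dense}.

Let $B_i$ be the $i$-th projection of $B$. It is an algebraic submodule, by the
remark after Lemma \ref{lem:cone}. Let $I=\{i\colon B_i\neq0\}$. For $i\in I$,
minimality shows that $B\to B_i$ is an isogeny and that $B_i$ is simple. So
\begin{equation}\label{eq:ranks}
\dim B_i=\dim B\quad\text{and}\quad p^i\rk B_i=\rk(B,\Psi)\qquad(i\in I).
\end{equation}
The $B_i$, $i\in I$, are thus simple and pairwise non-isogenous. Hence the sum
map $\prod B_i\to E$ has finite kernel, and $H\neq0$.

If $E$ is balanced, then $|I|=1$ by \eqref{eq:ranks}, which gives (c). By Lemma
\ref{lem:cone}, $B$ contains $\exp\bigl((c_i'\zeta^{p^i})_i\bigr)$ for some
$c'\neq0$ supported on $I$. By \eqref{eq:ranks} we have
$p^{\max I-\min I}\leq r$. Taking $\zeta^{p^{\min I}}$ as the new variable gives
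(a).

For (b), put $C_j=\sum_{i\neq j}B_i$ and $\tilde H=B+\prod_{j=0}^kC_j$. This is
a connected $\Psi$-stable subgroup of $E^{k+1}$. The finiteness of the kernel
above shows that $\bigcap_jC_j$ is finite and that
$\bigcap_j(C_j+E_\tors)=E_\tors$. Now $(x,\dots,x)\in\tilde H$ if and only if
there is $b\in B$ with $x-\beta(b)\in C_j$ for all $j$. So the preimage of
$\tilde H$ under the diagonal map is $H+\bigcap_jC_j$. In the same way, the
preimage of $\tilde H+E_\tors^{k+1}$ is $H+E_\tors$.

Let $F\colon E^{k+1}\to E^{k+1}$ be the bijective homomorphism that raises the
coordinates of the $i$-th factor to the power $p^{k-i}$. It conjugates $\Psi$ to
an abelian endomorphism $\Psi'$ with $d\Psi'=\theta^{p^k}$. Let
$E'=E^{k+1}/F(\tilde H)$, with $t$ acting by $\Psi'$, and let $\pi(x)$ be the
class of $F(x,\dots,x)$. Since $\tilde H$ is divisible, torsion points of $E'$
lift to torsion points. If $\Gamma$ has finite rank, then $\Gamma^{k+1}$ has
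finite rank under $\Psi$. This proves (b).
\end{proof}

Now let $X\subseteq E$ be the zero set of polynomials $f_j$ with coefficients in
$K$. Define
\[ Z(X)=\{x\in X\colon x+B_\ell\subseteq X\text{ for some }\ell\neq0\}. \]
For $c=(c_1,\dots,c_d)\in\TT_E^d$ put $\ell_c(\zeta)=\sum c_i\zeta^i$, and
expand
\begin{equation}\label{eq:F}
f_j\bigl(x+\exp\ell_c(\zeta)\bigr)=\sum_{s\geq0}F_{j,s}(x,c)\,\zeta^s.
\end{equation}
The $F_{j,s}$ are polynomials over $K$. They are homogeneous of weight $s$ in
$c$, when $c_i$ has weight $i$.

\begin{prop}\label{prop:Z}
\leavevmode
\begin{enumerate}[(a)]
\item For each $d\geq r$ there is $N\geq1$ such that a point $x\in X$ lies in
$Z(X)$ if and only if the $F_{j,s}(x,\cdot)$, $s\leq N$, have a common zero
$c\neq0$. The set $Z(X)$ is closed, Galois stable and compatible with
extensions of $\Omega$.
\item If $X$ is irreducible and $Z(X)=X$, then $X+B_\ell=X$ for some
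$\ell\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:quot}(a), curves of degree at most $d$ suffice in the
definition of $Z(X)$. Finitely many of the $F_{j,s}$ generate the ideal of all
of them, and weighted projective space is complete. This proves (a).

For (b), take $x\in X$ generic over $\bar K$ and $\ell\neq0$ with
$x+B_\ell\subseteq X$. The closed set $\{x'\colon x'+B_\ell\subseteq X\}$ is
defined over $\bar K$ by Proposition \ref{prop:alw}. So it contains $X$.
\end{proof}

For products of Drinfeld modules, Ghioca \cite{Gh3} proved a closedness result
of the same kind. The next three sections are devoted to the following theorem.

\begin{thm}\label{thm:finite}
If $\Gamma\subseteq E(\Omega)$ has finite rank, then
$(X\setminus Z(X))\cap\Gamma$ is finite.
\end{thm}

\section{Reduction modulo a prime}\label{sec:local}

We first record a lemma on recurrent sequences in an algebraically closed field
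with a real valuation $v$. Polynomials act on sequences through the shift.

\begin{lem}\label{lem:sep}
Let $\lambda>0$. For $1\leq s\leq n$, let $(y_i^{(s)})_{i\geq0}$ be a sequence
killed by a monic polynomial $U_s$ of degree at most $b$, all of whose roots
have valuation $\lambda s$. If $v(\sum_sy^{(s)}_i)\geq\nu$ for all $i$, then
$v(y_i^{(s)})\geq\nu-\lambda b^2n^2$ for all $i$ and $s$.
\end{lem}
\begin{proof}
The resultant of $U_s$ and $\prod_{s'\neq s}U_{s'}$ has valuation at most
$\lambda b^2n^2$. It is a combination of these two polynomials with integral
polynomial coefficients. Apply this combination to $y^{(s)}$, and note that
$\prod_{s'\neq s}U_{s'}$ has the same effect on $y^{(s)}$ as on the sum.
\end{proof}

From now on $d=r!\,gD$. The essential feature of the next proposition is that
$m$ does not depend on the prime.

\begin{prop}\label{prop:local}
For each $N\geq1$ there is $m$, depending only on $N$, $g$, $r$ and $D$, with
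the following property. Take any local model and polynomials $f_j\in\CO[x]$ that
vanish at $0$. Define $F_{j,s}(c)=F_{j,s}(0,c)$ by \eqref{eq:F}. Suppose that
the $F_{j,s}$, $s\leq N$, have integral coefficients, and that their reductions
have no common zero $c\neq0$. Then $0$ is an isolated point of the algebraic set
\[ \bigl\{y\in\bar\FF_p^{\,g}\colon f_j(\phi_{\fp^m}(y))\equiv0\bmod\eps^m
\text{ for all }j\bigr\}. \]
\end{prop}
\begin{proof}
Put $b=(r+1)^N$, $C_1=Dr^2d^2$ and $C_2=Db^2N^2$. Choose an integer $\nu$ with
\begin{equation}\label{eq:nu}
(\nu-C_1)/d>D(N+1)+C_2,
\end{equation}
and let $m=(N+1)\nu$.

Suppose that $0$ is not isolated. Then the set contains a nonzero arc
$y\in(\eta\bar\FF_p[[\eta]])^g$. Let $\CR=\bar\FF_p[[\eta,\eps]]$ and
$x=\phi_{\fp^m}(y)\in(\eta\CR)^g$. We have $f_j(x)\in\eps^m\CR$. Also
$x\not\equiv0\bmod\eps$, because $\phi_{\fp^m}$ is finite on $\bar E$. Let
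$\sigma$ be the continuous endomorphism of $\CR$ that fixes $\eps$ and is the
$Q$-th power on $\bar\FF_p[[\eta]]$. It fixes $\CO$, so
\begin{equation}\label{eq:approx}
f_j(\sigma^ix)\in\eps^m\CR\qquad(i\geq0).
\end{equation}

\emph{A recurrence.} The completion $A_\fp$ embeds in $\CO$, and by continuity
it acts on points with coordinates in the maximal ideal of $\CR$. Factor the
polynomial of Lemma \ref{lem:model} over $A_\fp$ as $P=P_0P_+$. Here the roots
of $P_0$ are units and those of $P_+=\sum a_kT^k$ are not. By the value of
$P(0)$, the roots of $P_+$ have valuations in
$\{\lambda,2\lambda,\dots,d\lambda\}$, where $\lambda=e/r!\leq D$.

Since $P_0(0)$ is a unit, $P_0(\Fr)$ is injective on arcs of $\bar E$ through
$0$. Hence $\sum_k\phi_{a_k}(\sigma^ky)\equiv0\bmod\eps$. Applying
$\phi_{\fp^m}$ and $\sigma^i$, we get
\begin{equation}\label{eq:rec}
\sum_k\phi_{a_k}(\sigma^{i+k}x)\equiv0\bmod\eps^m\qquad(i\geq0).
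\end{equation}

For $w>0$ let $v_w$ be the monomial valuation on $\CR$ with $v_w(\eps)=1$ and
$v_w(\eta)=w$. The function $w\mapsto v_w(x)$ is continuous, and it tends to $0$
and to $\infty$ at the two ends. Choose $w$ with $v_w(x)=\nu$, and extend $v_w$
to a valuation $v$ of a complete algebraically closed field. Note that
$v(\sigma^ix)=v_{Q^iw}(x)\geq\nu>e$.

By Lemma \ref{lem:model}(b) we can write $\sigma^ix=\exp z_i$, with
$v(z_i)\geq\nu=v(z_0)$. Then \eqref{eq:rec} says that
$v(\sum_ka_kz_{i+k})\geq m$. Replace $(z_i)$ by the exact solution of this monic
recurrence with the same initial terms. Each $z_i$ changes by a vector of
valuation at least $m$. So we still have $v(z_i)\geq\nu=v(z_0)$, and
\eqref{eq:approx} gives
\begin{equation}\label{eq:small}
v(f_j(\exp z_i))\geq m\qquad(i\geq0).
\end{equation}

\emph{Separating the slopes.} Write $z_i=\sum_{k=1}^dz_i^{(k)}$, where the
sequence $z^{(k)}$ is killed by the factor of $P_+$ whose roots have valuation
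$\lambda k$. Put
\[ \mathbf z_i=(z_i^{(1)},\dots,z_i^{(d)}),\qquad
\mu=\min_{i,k}v(z_i^{(k)})/k. \]
The minimum is attained, since the recurrences are monic and integral. By Lemma
\ref{lem:sep} we have $(\nu-C_1)/d\leq\mu\leq\nu$. In particular $\mu>e$.

By Lemma \ref{lem:model}(b), $v(F_{j,s}(\mathbf z_i))\geq(\mu-e)s$ and
$f_j(\exp z_i)=\sum_{s\geq1}F_{j,s}(\mathbf z_i)$. With \eqref{eq:small} this
yields
\[ v\Bigl(\sum_{s=1}^NF_{j,s}(\mathbf z_i)\Bigr)\geq(\mu-e)(N+1). \]
For $s\leq N$, the sequence $i\mapsto F_{j,s}(\mathbf z_i)$ is a linear
combination of products of at most $N$ solutions of the recurrences above, with
total weight $s$. Such products span a shift-stable space of dimension at most
$b$, on which the eigenvalues of the shift have valuation $\lambda s$. So Lemma
\ref{lem:sep} gives
\[ v(F_{j,s}(\mathbf z_i))\geq(\mu-e)(N+1)-C_2\qquad(s\leq N). \]

Take $i$ at which the minimum $\mu$ is attained, and an element $\rho$ with
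$v(\rho)=\mu$. Put $c_k=z_i^{(k)}/\rho^k$. Then $c$ is integral and has nonzero
reduction. By homogeneity and \eqref{eq:nu},
\[ v(F_{j,s}(c))\geq\mu-e(N+1)-C_2>0\qquad(s\leq N). \]
This contradicts the hypothesis.
\end{proof}

\section{Finitely generated modules}\label{sec:fg}

We use Siu's theorem in the following form. The proof given in
\cite[Theorem 2.2.15]{Laz} works in every characteristic.

\begin{fact}\label{fact:siu}
If $L$ and $H$ are nef divisors on a projective variety of dimension $n$, and
$L^n>n\,L^{n-1}\cdot H$, then $L-H$ is big.
\end{fact}

\begin{prop}\label{prop:fg}
Theorem \ref{thm:finite} holds when $\Gamma$ is finitely generated.
\end{prop}
\begin{proof}
Choose $K$ so that $\Gamma\subseteq E(K)$ and the $f_j$ have coefficients in
$K$. This determines $D$ and $d$. Take $N$ from Proposition \ref{prop:Z}, and
then $m$ from Proposition \ref{prop:local}.

\emph{Jets.} Let $\partial\colon K\to K[[\eps]]$ be the ring homomorphism that
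is the identity modulo $\eps$, sends $u_1$ to $u_1+\eps$ and fixes
$u_2,\dots,u_l$. It maps $R$ into $R[[\eps]]$. Let $J\cong\GG_a^{gm}$ be the
group with $J(K')=(K'[\eps]/\eps^m)^g$. We write $J=E\oplus J_0$, where $E$
consists of the constants and $J_0$ of the multiples of $\eps$.

Applying $\partial$ to the coefficients of $\phi_a$ gives an endomorphism
$\Phi_a$ of $J$. Applying it to coordinates gives an injection
$\iota\colon E(K)\to J(K)$, with $\iota\circ\phi_a=\Phi_a\circ\iota$. The map
$\Phi_a$ preserves $J_0$. On $J_0$ it has degree less than $m$ \emph{for every}
$a$, because $\tau^i$ kills $J_0$ when $p^i\geq m$. We also have
\begin{equation}\label{eq:hjet}
h(\iota x)\ll h(x)+1\qquad(x\in E(K)).
\end{equation}
For elements of $K_0$ this is the quotient rule. In general, expand in a basis
of $K$ over $K_0$. The coefficients are fixed linear combinations of conjugates,
so their heights are $\ll h(x)+1$.

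Suppose that $S=(X\setminus Z(X))\cap\Gamma$ is infinite. Let $Y$ be an
irreducible component of the closure of $\iota(S)$, of dimension $n\geq1$. Its
$K$-points are dense, so it is defined over $K$ and geometrically integral.
After translating $X$ by a point of $S\cap\iota^{-1}(Y)$, we may assume that
$0\in S$ and $0\in Y$. The equations $f_j^\partial(\xi)\equiv0\bmod\eps^m$ hold
for $\xi\in Y$.

\emph{Choice of a prime.} The polynomials $F_{j,s}(0,c)$, $s\leq N$, have no
common zero $c\neq0$. So a power of each coordinate of $c$ lies in the ideal
they generate. Let $R$ contain the coefficients of these identities and of the
$f_j$, and the inverses of $\theta^{p^i}-\theta$ for $1<p^i\leq N$. Then the
terms of $\exp$ of degree at most $N$ are defined over $R$.

Choose $\fs$ and $\fp$ as in Section \ref{ss:local}, and take the local model
with $\eps_2=\dots=\eps_l=0$. The map $R\to\CO$ is then $\partial$ followed by
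reduction modulo $\fs$, and the hypothesis of Proposition \ref{prop:local}
holds. Put $a=\fp^m$ and $\delta=\deg\phi_a$. Modulo $\fs$, the map $\Phi_\fp$
raises the $\eps$-order on $J_0$. Therefore
\begin{equation}\label{eq:kill}
\Phi_a|_{J_0}\equiv0\bmod\fs.
\end{equation}

For $k\geq1$ consider the homomorphism
\[ \psi_k\colon E\times J_0\to J,\qquad\psi_k(y,w)=\Phi_a^k(y)+w. \]
It is finite and flat of degree $\delta^k$ over $R$, and \'etale over $K$. Put
$Y_k=\psi_k^{-1}(Y)$.

\begin{claim}\label{claim:deg}
There is a tuple $w_I$ of $n$ coordinates on $J_0$ such that, for every $k$ and
every component $Y'$ of $Y_k$ over $\bar K$, the map $w_I\colon Y'\to\Af^n$ is
dominant of degree at least $\deg(Y'/Y)/\delta$.
\end{claim}
\begin{proof}[Proof of the claim]
Let $\CV\subset K$ be the valuation ring of the order of vanishing at $\fs$,
with uniformizer $\pi$. Let $B$ be the image of $\CV[J]$ in $K[Y]$, and let
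$B_k$ be its base change under $\psi_k$. Then $B_k$ is flat over $\CV$, and
$B_k\otimes K=K[Y_k]$.

The special fibre $\Spec B_1/\pi$ has pure dimension $n$ and contains the
origin. Its intersection with $w=0$ lies in the algebraic set of Proposition
\ref{prop:local}, so the origin is isolated in this intersection. Hence some $n$
coordinates $w_I$ are algebraically independent on a component of the special
fibre. Let $\mathcal K$ be the function field of that component.

Write $\Phi_a^{k-1}(y)=y_1+w'$ with $y_1\in E$ and $w'\in J_0$, and put
$w_1=w+\Phi_a(w')$. Then $\psi_k(y,w)=\psi_1(y_1,w_1)$. This makes $B_k$ a
finite flat $B_1$-algebra of rank $\delta^{k-1}$. By \eqref{eq:kill} we have
$w_1\equiv w\bmod\pi$.

Choose $\delta^{k-1}$ elements $b_i\in B_k$ that form a basis of
$B_k\otimes_{B_1}\mathcal K$. They are linearly independent over $K[w_I]$.
Indeed, by flatness a relation can be scaled to have coefficients in $\CV[w_I]$,
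not all divisible by $\pi$. Since $w\equiv w_1$, it would then give a nontrivial
relation over $\mathcal K$.

So the degrees of $w_I$ on the components of $Y_k$ add up to at least
$\delta^{k-1}$, while their degrees over $Y$ add up to $\delta^k$. The
components are permuted transitively by the translations in $\ker\psi_k$, which
preserve both degrees. The claim follows.
\end{proof}

\emph{A height inequality.} Let $Y'$ be a component of $Y_k$. On $Y'$ put
$\xi=\psi_k(y,w)$, and let $x=\phi_a^k(y)$ be the constant term of $\xi$. Write
$\Phi_a(y)=\phi_a(y)+\chi(y)$, with $\chi\colon E\to J_0$. Then
\[ w=\xi-x-\sum_{i=0}^{k-1}\Phi_a^{k-1-i}\bigl(\chi(\phi_a^i(y))\bigr). \]
Consider an absolute value on $\bar K(Y')$ that is trivial on $\bar K$. Lemma
\ref{lem:expand} gives $\log^+|\phi_a^i(y)|\leq C\log^+|x|$ for $i\leq k$.
Hence $\log^+|w|\leq c\log^+|\xi|$, for an integer $c$ independent of $k$.

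Take a normal projective model of $Y'$ on which $\xi$ and $w_I$ define morphisms
to projective spaces. Let $H$ and $L$ be the pullbacks of the hyperplanes at
infinity under these two morphisms. They are nef, and $cH-L$ is effective.
Together with Claim \ref{claim:deg}, this gives
\[ L^{n-1}\cdot H\leq c^{n-1}H^n=c^{n-1}\deg(Y'/Y)\deg Y
\leq c^{n-1}\delta\deg Y\cdot L^n. \]
Fix an integer $C'>nc^{n-1}\delta\deg Y$. It is independent of $k$, and $C'L-H$
is big by Fact \ref{fact:siu}. So there is a dense open subset $U_k\subseteq Y$
such that
\begin{equation}\label{eq:height}
h(\psi_k(y,w))\leq C'h(w)+O_k(1)\qquad\text{whenever }\psi_k(y,w)\in U_k.
\end{equation}

\emph{Descent.} Fix a finite set of representatives $\gamma$ of
$\Gamma/\phi_a^k\Gamma$, and write $\iota\gamma=\psi_k(y_\gamma,w_\gamma)$ over
$\bar K$. Let $x\in S$ with $\iota x\in U_k$. Write $x=\phi_a^k(x')+\gamma$ with
$x'\in\Gamma$, and $\iota x'=x'+w'$ with $w'\in J_0$. Then
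\[ \iota x=\psi_k(x'+y_\gamma,\,w),\qquad\text{where }
w=\Phi_a^k(w')+w_\gamma. \]
The degree bound on $J_0$, \eqref{eq:hjet} and Lemma \ref{lem:expand} give
\[ h(w)\leq m\,h(w')+O_k(1)\leq C''\lambda^{-k}h(x)+O_k(1), \]
where $C''$ and $\lambda>1$ are independent of $k$. By \eqref{eq:height},
\[ h(x)\leq h(\iota x)\leq C'C''\lambda^{-k}h(x)+O_k(1). \]
For a fixed large $k$ this bounds $h(x)$. So $\iota(S)\cap U_k$ is finite, which
is impossible because it is dense in $Y$.
\end{proof}

\section{Modules of finite rank}\label{sec:rank}

Let $\sigma\in\Gal(K^\sep/K)$. Let $P=\sum a_iT^i\in A[T]$ be monic of degree
$k$, and suppose that all its roots satisfy $|\omega|_\infty>1$. Put
\[ P(\sigma)u=\sum_i\phi_{a_i}(\sigma^iu),\qquad
T_\sigma=\{u\in E_\tors\colon P(\sigma)u=0\}. \]

\begin{prop}\label{prop:mm}
If $V\subseteq E$ is irreducible and $V\cap T_\sigma$ is dense in $V$, then $V$
is a coset of some $B_\ell$.
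\end{prop}
\begin{proof}
Let $\Psi$ be the isogeny of $E^k$ given by the companion matrix of $P$. For
$u\in T_\sigma$ put $\hat u=(u,\sigma u,\dots,\sigma^{k-1}u)$, so that
$\Psi(\hat u)=\widehat{\sigma u}$. The variety $V$ is defined over $K^\sep$, so
a power of $\sigma$ preserves it. Hence a power of $\Psi$ permutes the set
$\{\hat u\colon u\in V\cap T_\sigma\}$, and also the components of its closure.

Choose a component whose first projection is dense in $V$, and a point $\hat u$
on it. Let $W$ be the translate of this component by $-\hat u$. Some power of
$\Psi$ fixes $\hat u$ and preserves $W$. Lemma \ref{lem:cone} applies to this
power, with weights $n_i$ proportional to the numbers $\log|\omega|_\infty$.

Let $\mathcal C'$ be a component of dimension $\dim W$ of the resulting cone.
Let $\sum c_i$ be a generic point of $\mathcal C'$ over $\bar K$, and put
$\ell=\sum c_i\zeta^{n_i}$. Then $B_\ell\subseteq W$, and $B_\ell$ is defined
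over $\bar K$ by Proposition \ref{prop:alw}.

Suppose that $f\in I(B_\ell)$ has coefficients in $\bar K$. The homogeneous
components of $f\circ\exp$ vanish at $\sum c_i$, hence on $\mathcal C'$. So
$\exp$ maps the germ of $\mathcal C'$ into $B_\ell$, and
$\dim B_\ell\geq\dim W$. Thus $W=B_\ell$, and it remains to project to the first
factor.
\end{proof}

\begin{prop}\label{prop:unif}
There is a constant $C$ such that every coset of $T_\sigma$ in $E(\bar K)$
contains at most $C$ points of $X\setminus Z(X)$.
\end{prop}
\begin{proof}
Suppose not, and pass to a nonprincipal ultrapower $\Omega^*$ of $\bar K$. Let
$T^*$ be the ultrapower of $T_\sigma$. There is $x\in E(\Omega^*)$ for which
\[ S^*=\{u\in T^*\colon x+u\in X\setminus Z(X)\} \]
is infinite. Let $Y$ be a component of positive dimension of its Zariski
closure. It is defined over a finitely generated extension $K'$ of $\bar K$. By
saturation there are points $y_1,y_2,\ldots\in S^*\cap Y$ that are generic on
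$Y$ and independent over $K'$.

Let $V_i\subseteq E^i$ be the locus of $(y_1,\dots,y_i)$ over $\bar K$. By
\L{}o\'s's theorem $T_\sigma^i$ is dense in $V_i$. So $V_i$ is a coset, by
Proposition \ref{prop:mm} applied to $E^i$. Since
$\dim V_i\leq i\dim Y+\operatorname{trdeg}(K'/\bar K)$, there is $i$ with
$\dim V_i-\dim V_{i-1}\leq\dim Y$.

The fibre of $V_i\to V_{i-1}$ over $(y_1,\dots,y_{i-1})$ is a finite union of
cosets of a connected group $H$. This group is defined over $\bar K$ and has
dimension at most $\dim Y$. The fibre contains $y_i$, so it contains $Y$. Thus
$Y$ is a coset of $H$.

Taking differences shows that $T^*$, and hence $T_\sigma$, is dense in $H$. By
Proposition \ref{prop:mm} we have $H=B_\ell$ with $\ell\neq0$. Therefore
$x+Y\subseteq Z(X)$, contrary to $S^*\cap Y\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We may assume that $\Gamma$ is the division hull of a module $\Gamma_0$
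generated by $\gamma_1,\dots,\gamma_k\in E(K)\cap R^g$. Then
$\Gamma\subseteq E(K^\sep)$, the points of $\Gamma$ are integral over $R$, and
$S=(X\setminus Z(X))\cap\Gamma$ is Galois stable. The difference of two
conjugates of a point of $\Gamma$ is torsion. We first show that the points of
$S$ have bounded degree over $K$.

Take a local model with $\eps,\eps_2,\dots,\eps_l$ algebraically independent.
It embeds $K$ in $L=\FF_Q((\eps))$. Let $\sigma\in\Gal(L^\sep/L)$ be a lift of
Frobenius, and let $P$ be as in Lemma \ref{lem:model}. We need three remarks.
\begin{enumerate}[(i)]
\item A torsion point $u$ with reduction $0$ is killed by a power of $\fp$. Only
finitely many such points have degree at most a given bound over $L^\ur$.
Indeed, the degree bounds $v(u)$ from below. So by Lemma \ref{lem:model}(b) a
bounded power of $\phi_\fp$ sends $u$ into $\{v>e\}$, which contains no nonzero
torsion.
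\item Only finitely many torsion points have bounded degree over $L$. Their
reductions lie in a finite set, and (i) applies to their differences.
\item For every torsion point $u$, the point $P(\sigma)u$ has reduction $0$. So
by (i), $T_\sigma$ contains all torsion of order prime to $\fp$.
\end{enumerate}

Take a second such model with a different prime. By (iii), its group
$T_{\sigma'}$ contains all $\fp$-power torsion. Let $x\in S$. If $\rho$ lies in
the inertia group of $L$, then $\rho x-x$ has reduction $0$, so it lies in
$T_{\sigma'}$. By Proposition \ref{prop:unif}, the points of $S$ have bounded
degree over $L^\ur$.

Next let $\rho\in\Gal(L^\sep/L)$. The torsion point $P(\sigma)(\rho x-x)$ has
reduction $0$ and bounded degree over $L^\ur$. By (i) it lies in a fixed finite
set. So the points $\rho x$ lie in boundedly many cosets of $T_\sigma$. By
Proposition \ref{prop:unif} again, the points of $S$ have bounded degree over
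$L$.

Finally, for $\rho\in\Gal(K^\sep/K)$ both $x$ and $\rho x$ lie in $S$. So
$\rho x-x$ lies in a fixed finite set, by (ii). This bounds $[K(x):K]$.

For nonzero $a\in A$ consider the finite set
\[ \mathcal F_a=\Bigl\{x\colon\phi_a(x)=\sum_i\phi_{a_i}(\gamma_i)
\text{ for some $a_i$ with }\deg a_i<\deg a\Bigr\}. \]
By Euclidean division, $\Gamma=\Gamma_0+\bigcup_a\mathcal F_a$. For the same
reason, $\phi_{t^j}$ maps $\mathcal F_a$ into $\mathcal F_a+\Gamma_j$, where
$\Gamma_j=\{\sum\phi_{b_i}(\gamma_i)\colon\deg b_i<j\}$ is finite and
independent of $a$. Lemma \ref{lem:expand}, with $j$ fixed and large, now gives
\[ \max_{\mathcal F_a}h\leq\tfrac12\max_{\mathcal F_a}h+O(1). \]
So $h$ is bounded on $\bigcup_a\mathcal F_a$, and this union has only finitely
many points of bounded degree. Hence $S$ lies in a finitely generated module,
and Proposition \ref{prop:fg} shows that $S$ is finite.
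\end{proof}

\section{Mordell--Lang for abelian $t$-modules}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Passing to the components of the closure of $X\cap\Gamma$, we may assume that
$X$ is irreducible and that $X\cap\Gamma$ is dense in $X$. After a translation,
$0\in X$. We show that $X$ is a subgroup with dense torsion. The proof is by
induction on $\dim X$, for all abelian $t$-modules at once.

Suppose $\dim X>0$. Since $Z(X)$ is closed, Theorem \ref{thm:finite} gives
$Z(X)=X$. By Proposition \ref{prop:Z}(b), $X$ is stabilized by some
$B_\ell\neq0$. Take $H\subseteq B_\ell$ and $\pi\colon E\to E'$ as in Lemma
\ref{lem:quot}.

The map $E/H\to E'$ is finite. So $\pi(X)$ is closed, of dimension
$\dim X-\dim H$. It has a dense subset contained in a module of finite rank. By
induction, $\pi(X)$ is a subgroup with dense torsion. Comparing dimensions, we
see that $X$ is the identity component of $\pi^{-1}(\pi(X))$.

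The preimage of the torsion of $\pi(X)$ is dense in $\pi^{-1}(\pi(X))$ and lies
in $H+E_\tors$. Since torsion is dense in $H$, it is dense in $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pure}]
Under either hypothesis, $E$ is balanced as a module over $\FF_p[t^n]$. If $E$
is pure, then it remains pure for this action, and all its subquotients have the
same weight $\dim/\rk$ \cite[\S1]{And}. Suppose that $E$ is a power of a simple
module $E_0$, and let $S\subseteq E_0$ be a simple algebraic
$\FF_p[t^n]$-submodule. The groups $\phi_a(S)$, $a\in\FF_q[t]$, generate $E_0$.
So all simple subquotients of $E$ are isogenous to $S$.

For balanced $E$, the group $H$ in the preceding proof is an algebraic
submodule, by Lemma \ref{lem:quot}(c). We may then take for $\pi$ the quotient
map $E\to E/H$, and $E/H$ is again balanced. The same induction shows that $X$
is stable under $\phi_{t^n}$. By the remark after Lemma \ref{lem:cone}, it is
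stable under all of $\FF_q[t^n]$.
\end{proof}

\end{document}
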